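\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsthm, amssymb}
\title{A locally contractible Polish group which is not an algebraic ANR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}

\begin{document}

\begin{abstract}
The homeomorphism group of a compact manifold is locally contractible, and its classification depends on how much of ANR theory follows from this fact. Cauty asserted that every locally equiconnected metrizable space, in particular every locally contractible metrizable group, is an algebraic ANR, that is, satisfies the chain version of Lefschetz's criterion. We show that this is false. We construct a separable $F$-space $E$ and a compact set $K\subset E$ such that no subspace of $E$ containing $K$ is an algebraic ANR over $\QQ$.
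\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the ANR condition in the study of homeomorphism groups. For a manifold $M$ let ${\mathcal H}(M)$ denote its homeomorphism group with the compact-open topology. Yagasaki \cite{Ya} identified the identity components of ${\mathcal H}(M)$ and of its PL and Lipschitz subgroups, for noncompact surfaces $M$, as tuples of infinite-dimensional manifolds. The characterization used there requires the ambient group to be an ANR. For surfaces this goes back to Luke and Mason \cite{LM}. For a Polish group which is not locally compact, the ANR property is equivalent to being an $\ell_2$-manifold \cite{DT}. Whether it holds for ${\mathcal H}(M)$ when $M$ is compact of higher dimension is the Homeomorphism Group Problem \cite{We}.

In every dimension it is known that ${\mathcal H}(M)$ is locally contractible for compact $M$ \cite{Ce, EK}. Thus one wants to know how much of the ANR property a locally contractible group must have. Cauty gave two answers.

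\renewcommand{\labelenumi}{(\Roman{enumi})}
\begin{enumerate}
\item There is a metric linear space which is not an AR \cite{Ca1}.
\item Every locally equiconnected metrizable space is an \emph{algebraic ANR} \cite{Ca3}. This class includes all locally contractible metrizable groups and all convex subsets of metric linear spaces.
\end{enumerate}
Algebraic ANR's are defined by replacing maps with chain maps in Lefschetz's criterion for ANR's (see Section 2). The assertion (II) says that a failure such as (I) is invisible to homology. It would give the homological form of the Homeomorphism Group Problem in all dimensions. It is also the basis of the Lefschetz--Hopf theorem in \cite{Ca3}, which contains Schauder's fixed point conjecture (cf.\ \cite{Ca2}).

We show that (II) is false, even for linear spaces. An $F$-space means a complete metric linear space.

\begin{theorem}
There exist a separable $F$-space $E$ and a compact subset $K\subset E$ such that no subspace $X$ with $K\subset X\subset E$ is an algebraic ANR over $\QQ$ or over $\mathbb Z$. This applies in particular to $E$ and to the $\sigma$-compact convex set ${\rm conv}\,K$.
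\end{theorem}

The homeomorphism group of the Hilbert cube $Q$ is an ANR \cite{Fe}. For its subgroups we obtain the following.

\begin{theorem}
The group ${\mathcal H}(Q)$ has a closed abelian subgroup which is contractible and locally contractible, but is not an algebraic ANR over $\QQ$.
\end{theorem}

Our proof uses only the definition given in \cite{Ca3}, and we have not located the faulty step in that paper. The spaces in Theorem 1.1 are in particular not ANR's. So we also obtain a proof of (I) which, unlike \cite{Ca1}, does not use Dranishnikov's dimension-raising cell-like maps \cite{Dr}.

We stress two limits of these results. They show that local contractibility alone cannot give even the homological form of the Homeomorphism Group Problem, but they do not decide that problem for any manifold. They invalidate the deduction of Schauder's conjecture from (II), but we do not construct a map without fixed points.

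The idea is as follows. On $R=S^3\vee S^4$ the fundamental class of $S^4$ defines a class $\tau$ in the cohomology twisted by the fundamental class of $S^3$. Twisted classes have no degree. Using Whitehead products we find maps $R^n\to R$ which pull $\tau$ back to the product of its $n$ copies. Iterating these maps gives a compactum $K$ on which $\tau$ factors at every scale, while it stays nonzero at every finite stage. We then give the space of measures on $K$ a norm such that a measure near $K$ has only a few heavy clusters at each scale. A selection with few values costs only a few factors of $\tau$, so $\tau$ vanishes on every finite-dimensional family near $K$.

Several ingredients come from earlier work. Metrizing the free vector space on a bad compactum is Cauty's idea \cite{Ca1}. Essential inverse limits of commutator maps and of Adams maps appear in \cite{CC, Ka}. Proposition 3.1 below is a rational form of Schwarz's cup-length estimate \cite{Sc}. Our norm is a supremum of norms of convergence in submeasure, as in \cite{HC}. For twisted de Rham cohomology see \cite{AS}.

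This paper is organized as follows. In Section 2 we recall the definition of algebraic ANR's and reduce Theorems 1.1 and 1.2 to one proposition. Section 3 treats twisted classes and selections with finitely many values. In Section 4 we construct $K$ and verify the factorization property. In Section 5 we construct $E$ and verify the vanishing property. Section 6 lists some problems. Maps are continuous. In Sections 3--5 a manifold is smooth, finite-dimensional, Hausdorff, second countable and without boundary.

\renewcommand{\labelenumi}{(\roman{enumi})}

\section{Algebraic ANR's}

\subsection{Definition} \mbox{}

Let $\Lambda=\QQ$ or $\mathbb Z$, let $X$ be a metrizable space, and let $S(X;\Lambda)$ be its singular chain complex. Suppose $P$ is a simplicial complex, $P_0$ is a subcomplex containing all vertices, and ${\mathcal U}$ is an open cover of $X$.

A \emph{partial algebraic realization} of $P$ relative to ${\mathcal U}$ is an augmentation-preserving chain map $\zeta:C(P_0;\Lambda)\to S(X;\Lambda)$ with the following property: for each simplex $\sigma$ of $P$, one member of ${\mathcal U}$ contains the supports of $\zeta(\sigma')$ for all faces $\sigma'$ of $\sigma$ lying in $P_0$. It is \emph{full} if $P_0=P$.

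The space $X$ is an \emph{algebraic ANR over $\Lambda$} if every open cover ${\mathcal U}$ has an open refinement ${\mathcal V}$ such that every partial algebraic realization relative to ${\mathcal V}$ extends to a full one relative to ${\mathcal U}$ \cite{Ca3}. With maps $|P_0|\to X$ in place of chain maps, this is Lefschetz's characterization of ANR's \cite{Hu}.

\subsection{Proof of Theorems 1.1 and 1.2} \mbox{}

The next statement will be proved in Sections 3--5.

\begin{proposition}
There exist
\begin{enumerate}
\item compact polyhedra $W_j$ $(j\geq0)$ in finite-dimensional normed spaces, and surjective maps $f_j:W_{j+1}\to W_j$, with inverse limit $K$ and projections $p_j:K\to W_j$,
\item closed connected oriented smooth manifolds $\Theta_j\subset W_j$,
\item a separable $F$-space $(E,\|\cdot\|)$ containing $K$ as a subspace, and a number $\eta>0$,
\end{enumerate}
with the following property. For $J\geq1$ let $g_J:\Theta_J\to W_1$ be the restriction of the bonding map, and put
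\[ Z_J=\{(\theta,\mu)\in\Theta_J\times E : \|\mu-k\|<\tfrac12 \text{ and } |g_J(\theta)-p_1(k)|<\eta \text{ for some } k\in K\}. \]
Then the projection $Z_J\to\Theta_J$ induces zero on $H_m(\ \cdot\ ;\QQ)$, where $m=\dim\Theta_J$.
\end{proposition}

\begin{proof}[Proof of Theorem 1.1]
Let $K\subset X\subset E$, and let ${\mathcal U}$ be the cover of $X$ by the open balls of radius $1/4$. Suppose that ${\mathcal V}$ is a refinement as in the definition. Choose $\delta>0$ such that every subset of $K$ of diameter less than $\delta$ lies in a member of ${\mathcal V}$.

For large $J$ all fibers of $p_J$ have diameter less than $\delta$. By compactness $\Theta_J$ has a triangulation $P$ such that
\[ \diam p_J^{-1}(\sigma)<\delta,\qquad \diam g_J(\sigma)<\eta \]
for each simplex $\sigma$. Since $p_J$ is onto, we can choose $k(\theta)\in p_J^{-1}(\theta)$ for each vertex $\theta$. This is a partial algebraic realization of $P$ relative to ${\mathcal V}$, defined on the $0$-skeleton. Extend it to a full realization $\zeta$ relative to ${\mathcal U}$. In either case of $\Lambda$ we may regard $\zeta$ as a rational chain map.

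Order the vertices of $P$ and write the fundamental cycle as $\sum_\sigma\epsilon_\sigma\sigma$, where $\sigma=[\theta_0,\dots,\theta_m]$ and $\epsilon_\sigma=\pm1$. Using the cross product of singular chains, put
\[ z=\sum_\sigma\epsilon_\sigma\sum_{i=0}^m\ [\theta_0,\dots,\theta_i]\times\zeta[\theta_i,\dots,\theta_m]. \]
This is a cycle in $\Theta_J\times E$, because the Alexander--Whitney diagonal, $\zeta$ and the cross product are chain maps. Since $\zeta$ preserves the augmentation, $z$ projects to the fundamental class of $\Theta_J$.

Let $(\theta,\mu)$ lie in the support of a term belonging to $\sigma$, and put $k=k(\theta_0)$. Then $\mu$ and $k$ lie in one member of ${\mathcal U}$, so $\|\mu-k\|<1/2$. Moreover $|g_J(\theta)-p_1(k)|=|g_J(\theta)-g_J(\theta_0)|<\eta$. Hence $z$ is a cycle in $Z_J$. This contradicts Proposition 2.1.
\end{proof}

If $X$ were an ANR, Lefschetz's criterion would extend the same vertex map to a ${\mathcal U}$-small map $\Theta_J\to X$, whose graph lies in $Z_J$. So $X$ is not an ANR either.

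\begin{proof}[Proof of Theorem 1.2]
Balls about $0$ in $E$ are balanced, so the additive group of $E$ is contractible and locally contractible. Every second countable topological group embeds in ${\mathcal H}(Q)$ as a topological subgroup \cite{Us}. The image of $E$ is closed because $E$ is complete.
\end{proof}

\section{Twisted classes and finite-valued selections}

\subsection{The order of a twisted class} \mbox{}

Let $L$ be a manifold. We consider real differential forms which need not be homogeneous. Let $F^p$ be the ideal of forms all of whose components have degree at least $p$. For a closed $3$-form $x$ put $D_x=d+x\wedge{}$. Then $D_x^2=0$, and for any $2$-form $\beta$ and any even form $y$ we have
\begin{equation}
D_{x-d\beta}(e^\beta\wedge\omega)=e^\beta\wedge D_x\omega,\qquad
D_{x+x'}(y\wedge\omega)=D_xy\wedge\omega+y\wedge D_{x'}\omega .
\end{equation}

A \emph{twisted cocycle} is a pair $(x,y)$ of a closed $3$-form $x$ and an even form $y$ with $D_xy=0$. We declare $(x,y)$ to be equivalent to
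\[ \bigl(x-d\beta,\ e^\beta\wedge(cy+D_x\alpha)\bigr) \]
for every $2$-form $\beta$, odd form $\alpha$ and real number $c\neq0$. An equivalence class is called a \emph{twisted class}. By (1) and its analogue for odd forms, the product $(x,y)(x',y')=(x+x',y\wedge y')$ is well defined on twisted classes. It commutes with pull-back by smooth maps.

Let $\tau$ be represented by $(x,y)$. We say that $\tau$ is \emph{trivial} if $y\in{\rm Im}\,D_x$, and we write $\ord\tau\geq p$ if $y\in{\rm Im}\,D_x+F^p$. These conditions do not depend on the representative.

\begin{lemma}
\begin{enumerate}
\item If $\ord\tau\geq p$ and $\ord\tau'\geq p'$, then $\ord\tau\tau'\geq p+p'$.
\item If $\ord\tau\geq p>\dim L$, then $\tau$ is trivial.
\item If $x=d\beta$, then $\tau$ is trivial iff the closed form $e^\beta\wedge y$ is exact.
\item Homotopic smooth maps induce the same pull-back of twisted classes.
\end{enumerate}
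\end{lemma}

\begin{proof}
The statements (i)--(iii) follow from the definitions and (1).

For (iv) let $(x,y)$ be a twisted cocycle on $L\times\RR$. Let $r(z,t)=(z,0)$, and let $H$ be the usual homotopy operator, so that $dH+Hd=1-r^*$. Taking $\beta=Hx$ we may assume that $x=r^*x$. Then $H$ anticommutes with $x\wedge{}$, and therefore $y-r^*y=D_xHy$. Thus $(x,y)$ is equivalent to $r^*(x,y)$, and its restrictions to all levels $L\times\{t\}$ are equivalent.
\end{proof}

By (iv) and smooth approximation, $f^*\tau$ is defined for every continuous map $f$ between manifolds, and depends only on the homotopy class of $f$.

\subsection{Finite-valued selections} \mbox{}

A \emph{$c$-sheeted map} means a surjective local diffeomorphism $q:\widetilde L\to L$ whose fibers have at most $c$ points. It need not be a covering map.

\begin{proposition}
Suppose $q:\widetilde L\to L$ is a $c$-sheeted map and $\tau_1,\dots,\tau_c$ are twisted classes on $L$ with $\ord q^*\tau_i\geq p$ for all $i$. Then $\ord(\tau_1\cdots\tau_c)\geq p$.
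\end{proposition}

\begin{proof}
Choose a locally finite open cover of $L$ with local sections $s_\nu$ of $q$, and a subordinate smooth partition of unity $\chi_\nu$. For $z\in L$ and $\xi\in q^{-1}(z)$ put
\[ \ell_\xi=\sum_{\nu\,:\,s_\nu(z)=\xi}d\chi_\nu(z)\in T_z^*L . \]
These covectors sum to zero, so they span a space of dimension at most $c-1$. Let ${\mathcal J}_z$ be the ideal which they generate in the exterior algebra of $T_z^*L$. Then ${\mathcal J}_z^c=0$.

Represent $\tau_i$ by $(x_i,y_i)$ and write $q^*y_i=D_{q^*x_i}\alpha_i+e_i$ with $e_i\in F^p$. Since $y_i=\sum_\nu\chi_\nu s_\nu^*q^*y_i$, we have
\[ y_i':=y_i-D_{x_i}\Bigl(\sum_\nu\chi_\nu s_\nu^*\alpha_i\Bigr)=\sum_\nu\chi_\nu s_\nu^*e_i-\sum_\nu d\chi_\nu\wedge s_\nu^*\alpha_i . \]
The first sum on the right lies in $F^p$. Two sections which agree at $z$ agree near $z$, so the value of $s_\nu^*\alpha_i$ at $z$ depends only on the point $s_\nu(z)$. Hence the value of the second sum at $z$ lies in ${\mathcal J}_z$. It follows that $y_1'\wedge\dots\wedge y_c'\in F^p$. This form represents $\tau_1\cdots\tau_c$.
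\end{proof}

The next lemma produces maps with a bounded number of sheets. The bound does not depend on the dimension of $L$ or of the normed space.

\begin{lemma}
Let $\{L_a\}_{a\in V}$ be a finite open cover of a manifold $L$, and let $u_a$ $(a\in V)$ be points of a normed space $Y$. Suppose that for each $z\in L$ the set $\{u_a: z\in L_a\}$ is covered by $N$ closed balls of radius $r>0$. Then there exist an $N^2$-sheeted map $q:\widetilde L\to L$ and a map $G:\widetilde L\to Y$ such that for each $\xi\in\widetilde L$ there is $a\in V$ with
\[ q(\xi)\in L_a,\qquad |G(\xi)-u_a|\leq 2r(2N)^N . \]
\end{lemma}

\begin{proof}
Take a partition of unity $\varphi_a$ with $\supp\varphi_a\subset L_a$, and put $B(z)=\{a: z\in\supp\varphi_a\}$. Then $B(z')\subset B(z)$ for $z'$ near $z$. Let $\rho_s=2r(2N)^s$ for $0\leq s\leq N$.

An \emph{$s$-cluster at $z$} is a nonempty set $S\subset B(z)$ such that $|u_a-u_{a'}|\leq\rho_s$ for $a,a'\in S$, and $|u_a-u_{a'}|>\rho_s$ for $a\in S$, $a'\in B(z)\setminus S$. Distinct $s$-clusters at $z$ are disjoint. Each of the $N$ balls meets at most one of them, since $\rho_s\geq2r$. So there are at most $N$ of them. We call a cluster $S$ \emph{positive} if $\sum_{a\in S}\varphi_a(z)>0$.

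(1) \emph{At each $z$ there is a positive $s$-cluster for some $s\in\{1,\dots,N\}$.} Let $\Gamma_s$ be the graph on $B(z)$ in which $a,a'$ are joined if $|u_a-u_{a'}|\leq\rho_s$. The number of its components lies between $1$ and $N$ and does not increase with $s$. Hence $\Gamma_{s-1}$ and $\Gamma_s$ have the same components for some $s\in\{1,\dots,N\}$. A shortest path in $\Gamma_{s-1}$ has at most two vertices in each ball. So any two points in one component are at distance at most $(2N-1)\rho_{s-1}<\rho_s$. Thus the components are $s$-clusters. They partition $B(z)$, so one of them is positive.

(2) Let $\widetilde L$ be the set of triples $(z,s,S)$, where $1\leq s\leq N$ and $S$ is a positive $s$-cluster at $z$. Put $q(z,s,S)=z$. Then $q$ is onto by (1), and its fibers have at most $N^2$ points.

For $T\subset V$ let $L_{s,T}$ be the set of $z$ at which $T\cap B(z)$ is a positive $s$-cluster. This set is open, because $B(z')\subset B(z)$ for $z'$ near $z$. The finitely many sections $z\mapsto(z,s,T\cap B(z))$ over the sets $L_{s,T}$ cover $\widetilde L$. If two of them agree at $z$, they agree near $z$. If they differ at $z$, they differ near $z$, since distinct $s$-clusters are disjoint and nonempty. Therefore these sections make $\widetilde L$ a Hausdorff second countable manifold and $q$ a local diffeomorphism.

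(3) Define
\[ G(z,s,S)=\sum_{a\in S}\varphi_a(z)u_a\Big/\sum_{a\in S}\varphi_a(z). \]
This is continuous on each section, because $\varphi_a(z)=0$ for $a\notin B(z)$. Its value lies within $\rho_s\leq\rho_N$ of $u_a$ for every $a\in S$, and $z\in L_a$ for these $a$.
\end{proof}

\section{The compactum $K$ and the factorization property}

\subsection{Factorization of a twisted class} \mbox{}

For even $d\geq4$ let $R_d=S^3\vee S^d\subset S^3\times S^d\subset\RR^4\times\RR^{d+1}$. We regard $S^3$ as the group of unit quaternions, with base point $1$. Choose closed round discs $\Delta\subset S^3$ and $\Delta'\subset S^d$ which miss the base points. Choose top-degree forms $x$ on $S^3$ and $y$ on $S^d$, of integral $1$, supported in these discs. Put
\[ O_d=\{(u,v): u\neq0,\ v\neq0,\ (u/|u|,v/|v|)\notin\Delta\times\Delta'\}. \]
This is an open neighborhood of $R_d$ in $\RR^4\times\RR^{d+1}$. Fix a deformation retraction of $O_d$ onto $R_d$.

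The pull-backs of $x$ and $y$ to $O_d$, denoted by the same letters, satisfy $x\wedge y=0$. So $(x,y)$ is a twisted cocycle. We denote its class by $\tau_d$. For a map $f$ defined on a product of the spaces $R_d$, let $\bar f$ be its extension to the corresponding product of the spaces $O_d$, obtained by first applying the retractions. The symbol $\times$ denotes the product of twisted classes pulled back from the factors.

\begin{lemma}
Let $(x',y')$ be a twisted cocycle on $O_{d_1}\times\dots\times O_{d_n}$, where $x'$ is cohomologous to $x_1+\dots+x_n$. Then it is either trivial or represents $\tau_{d_1}\times\dots\times\tau_{d_n}$.
\end{lemma}

\begin{proof}
We may assume that $x'=\sum x_i$. Let $A$ be the algebra of forms generated by the $x_i$ and $y_i$. It consists of closed forms and maps isomorphically onto the de Rham cohomology, by the K\"unneth theorem. Filter both $(A,x'\wedge{})$ and the complex of all forms with differential $D_{x'}$ by degree. The filtration is finite, and the inclusion induces an isomorphism of the $E_2$-terms. So the two complexes have the same cohomology.

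The first one is the tensor product of the complexes spanned by $1,x_i,y_i$, with differential $1\mapsto x_i$. Its cohomology is spanned by $y_1\wedge\dots\wedge y_n$. Hence $y'=c\,y_1\wedge\dots\wedge y_n+D_{x'}\alpha$ for some $c\in\RR$.
\end{proof}

From now on we write $R=R_4$, $O=O_4\subset\RR^9$ and $\tau=\tau_4$.

\begin{proposition}[Factorization property]
For each $n\geq1$ there is a surjective map $b_n:R^n\to R$ such that $\bar b_n^{\,*}\tau=\tau\times\dots\times\tau$ on $O^n$.
\end{proposition}

\begin{proof}
(1) Define $\pi:R_d\times R_e\to R_{d+e}$ as follows. On $S^3\times S^3$ it is the quaternion product. On $S^3\times S^e$ and $S^d\times S^3$ it is the projection to $S^3$. On $S^d\times S^e$ it is the collapse onto $S^d\wedge S^e=S^{d+e}$. These definitions agree on the overlaps, and $\pi$ is onto.

The map $\pi$ is the identity on both copies of $S^3$, so $\bar\pi^*[x]=[x_1]+[x_2]$. It maps $S^d\times S^e$ with degree $\pm1$ onto $S^{d+e}$, where $x=0$. By Lemma 3.1 (iii) the class $\bar\pi^*\tau_{d+e}$ is nontrivial on $S^d\times S^e$. Lemma 4.1 gives $\bar\pi^*\tau_{d+e}=\tau_d\times\tau_e$.

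(2) Define $w:R_{d+2}\to R_d$ to be the identity on $S^3$, and on $S^{d+2}$ the attaching map of the top cell of $S^3\times S^d$. The latter is the Whitehead product of the two inclusions. Then $w$ is onto and $\bar w^*[x]=[x]$.

Approximate the characteristic map of the top cell by a smooth map $\Phi:D^{d+3}\to S^3\times S^d$ which sends the boundary into the complement of $\Delta\times\Delta'$. Write $\Phi^*x=d\beta$ on $D^{d+3}$. As in Whitehead's formula for the Hopf invariant \cite{Wh}, Stokes' theorem gives
\[ \int_{S^{d+2}}e^\beta\wedge\Phi^*y=\int_{S^{d+2}}\beta\wedge\Phi^*y=\int_{D^{d+3}}\Phi^*(x\wedge y)=\pm1 . \]
So $\bar w^*\tau_d$ is nontrivial on $S^{d+2}$, and Lemma 4.1 gives $\bar w^*\tau_d=\tau_{d+2}$.

(3) Let $b_n$ be the composition $R^n\to R_{4n}\to R_4$ of $n-1$ maps given by (1), followed by $2n-2$ maps given by (2).
\end{proof}

\subsection{The inverse sequence} \mbox{}

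Put $n_j=2(j+3)^2$. Let $I_0$ be a single point and $I_{j+1}=I_j\times\{1,\dots,n_j\}$. The elements $(v,i)$ are the \emph{children} of $v\in I_j$. Define
\[ W_j=R^{I_j}\subset O^{I_j}\subset(\RR^9)^{I_j},\qquad \Theta_j=(S^4)^{I_j}\subset W_j . \]
We give $(\RR^9)^{I_j}$ the maximum $|\cdot|$ of the Euclidean norms of the factors.

Let $f_j:W_{j+1}\to W_j$ be the map whose $v$-th coordinate is $b_{n_j}$ applied to the coordinates indexed by the children of $v$. It is onto. Let $K$ be the inverse limit and $p_j:K\to W_j$ the projections. We fix a compatible metric on $K$.

By Proposition 4.1, for every map $F:L\to O^{I_{j+1}}$ on a manifold and every $v\in I_j$,
\begin{equation}
(\bar f_jF)_v^*\,\tau=\prod_{i=1}^{n_j}F_{(v,i)}^*\,\tau .
\end{equation}

\begin{lemma}
For $J\geq1$ the class $(f_0g_J)^*\tau$ on $\Theta_J$ is represented by $(0,\omega)$, where $\omega$ is a top-degree form with nonzero integral.
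\end{lemma}

\begin{proof}
By repeated use of (2), this class is the product of the pull-backs of $\tau$ under all coordinate maps $\Theta_J\to S^4\subset O$. On $S^4$ we have $x=0$ and $\int y=1$. So we can take $\omega=\bigwedge_{v\in I_J}y_v$.
\end{proof}

\section{The space $E$ and the vanishing property}

\subsection{Construction of $E$} \mbox{}

Choose $\gamma>0$ such that the open $2\gamma$-neighborhood of $R$ in $\RR^9$ lies in $O$. For $j\geq0$ choose $\gamma_j\in(0,\gamma]$ such that
\begin{equation}
u\in W_{j+1},\ |u'-u|<\gamma_j\quad\Longrightarrow\quad|\bar f_j(u')-f_j(u)|<\gamma .
\end{equation}
Put $N_j=j+2$, so that $n_j=2N_{j+1}^2$. Choose $r_j>0$ with
\begin{equation}
2r_j(2N_j)^{N_j}<\gamma_j .
\end{equation}

Next we choose finite partitions of unity $\{\psi_a\}_{a\in V_j}$ on $K$, with nonempty sets $K_a=\{\psi_a>0\}$, such that:
\begin{enumerate}
\item $\diam K_a<1/(j+1)$ and $\diam p_{j+1}(K_a)\leq r_j$ for $a\in V_j$;
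\item $V_{j+1}$ is divided into sets of \emph{successors} of the elements $a\in V_j$, and $\psi_a$ is the sum of the $\psi_{a'}$ over the successors $a'$ of $a$.
\end{enumerate}
To pass from $j$ to $j+1$, multiply by a sufficiently fine partition of unity and discard the zero products. Note that $K_{a'}\subset K_a$ if $a'$ is a successor of $a$. Fix points $k_a\in K_a$, and put
\[ t_0=\frac1{2|V_0|},\qquad t_{j+1}=\frac{t_j}{|V_{j+1}|}. \]

For $S\subset V_j$ let $h(S)$ be the least cardinality of a subset of $K$ which meets $K_a$ for every $a\in S$. The function $h$ is monotone and subadditive, and it vanishes only on the empty set.

Let $E_0$ be the real vector space with basis $K$. For $\mu=\sum_i\lambda_ik_i\in E_0$ put $\mu(a)=\sum_i\lambda_i\psi_a(k_i)$, and define $\|\mu\|$ as the infimum of the numbers $\varepsilon>0$ such that
\begin{equation}
h\bigl(\{a\in V_j:|\mu(a)|>\varepsilon t_j\}\bigr)\leq\varepsilon(j+1)\qquad\text{for all } j\geq0 .
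\end{equation}

\begin{lemma}
The function $\|\cdot\|$ makes $E_0$ a separable metric linear space containing $K$ as a subspace. The functionals $\mu\mapsto\mu(a)$ extend continuously to the completion $E$, and {\rm (5)} holds for every $\mu\in E$ with $\|\mu\|<\varepsilon$.
\end{lemma}

\begin{proof}
If $\mu$ involves $l$ points of $K$, then the left side of (5) is at most $l$. So (5) holds automatically for $j+1\geq l/\varepsilon$, and only finitely many $j$ remain. This shows that $\|\mu\|<\infty$ and that $\|\lambda\mu\|\to0$ as $\lambda\to0$. With $l=2$ it also shows that $\|k-k'\|\to0$ as $k'\to k$ in $K$.

Subadditivity of $h$ gives the triangle inequality, and monotonicity gives $\|\lambda\mu\|\leq\|\mu\|$ for $|\lambda|\leq1$.

If $\|\mu\|<\varepsilon<1/(j+1)$, then $|\mu(a)|\leq\varepsilon t_j$ for all $a\in V_j$. Hence the functionals are continuous. They separate the points of $E_0$, since $\diam K_a\to0$ as $j\to\infty$. Thus $\|\cdot\|$ is an $F$-norm. The inclusion of the compact space $K$ is continuous and injective, so it is an embedding, and its span $E_0$ is separable.

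Finally let $\mu\in E$ with $\|\mu\|<\varepsilon$, and fix $j$. Every $\mu'\in E_0$ close enough to $\mu$ satisfies $\|\mu'\|<\varepsilon$, and also $|\mu'(a)|>\varepsilon t_j$ for each $a\in V_j$ with $|\mu(a)|>\varepsilon t_j$. So (5) for $\mu'$ implies (5) for $\mu$.
\end{proof}

Let $U=\{\mu\in E:\|\mu-k\|<1/2\text{ for some }k\in K\}$, and for $\mu\in U$ put
\[ A_j(\mu)=\{a\in V_j:|\mu(a)|>t_j\}. \]

\begin{lemma}
Let $k\in K$ and $\|\mu-k\|<1/2$.
\begin{enumerate}
\item There is $a\in A_0(\mu)$ with $k\in K_a$.
\item Every $a\in A_j(\mu)$ has a successor in $A_{j+1}(\mu)$.
\item The set $\{p_{j+1}(k_a):a\in A_j(\mu)\}$ is covered by $N_j$ closed balls of radius $r_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $a\in V_0$ with $\psi_a(k)\geq1/|V_0|=2t_0$. Apply (5) to $\mu-k$ with $\varepsilon=1/2$ and $j=0$. It gives $|\mu(a)-\psi_a(k)|\leq t_0/2$, so $|\mu(a)|>t_0$.

(ii) The number $\mu(a)$ is the sum of the numbers $\mu(a')$ over at most $|V_{j+1}|$ successors $a'$.

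(iii) If $a\in A_j(\mu)$, then either $k\in K_a$ or $|(\mu-k)(a)|=|\mu(a)|>t_j/2$. By (5) we get $h(A_j(\mu))\leq1+(j+1)/2\leq N_j$. Choose at most $N_j$ points of $K$ meeting all $K_a$ with $a\in A_j(\mu)$, and take the balls centered at their images under $p_{j+1}$.
\end{proof}

\subsection{The vanishing property} \mbox{}

A \emph{$j$-pair} on a manifold $L$ is a pair of maps $\mu:L\to U$ and $F:L\to O^{I_{j+1}}$ such that for each $z\in L$ there is $a\in A_j(\mu(z))$ with
\[ |F(z)-p_{j+1}(k_a)|<\gamma_j . \]

\begin{proposition}[Vanishing property]
If $(\mu,F)$ is a $j$-pair on a manifold $L$ and $v\in I_j$, then the class $(\bar f_jF)_v^*\,\tau$ is trivial.
\end{proposition}

\begin{proof}
By Lemma 3.1 (ii) it suffices to show that this class has order at least $2^s$ for every $s\geq0$. We use induction on $s$, for all $j$, all manifolds and all $j$-pairs at once. The case $s=0$ holds because $y$ has degree $4$. Assume the statement for $s$, and let $(\mu,F)$ be a $j$-pair on $L$.

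(1) For $a\in V_{j+1}$ put
\[ L_a=\{z\in L: a\in A_{j+1}(\mu(z)),\ |F(z)-p_{j+1}(k_a)|<2\gamma\}. \]
These sets are open, and they cover $L$. Indeed, given $z$, take $a_0\in A_j(\mu(z))$ as in the definition of a $j$-pair. By Lemma 5.2 (ii) it has a successor $a\in A_{j+1}(\mu(z))$. Both $k_a$ and $k_{a_0}$ lie in $K_{a_0}$, so $|F(z)-p_{j+1}(k_a)|<\gamma_j+r_j<2\gamma$.

(2) By Lemma 5.2 (iii), we can apply Lemma 3.2 to this cover with
\[ u_a=p_{j+2}(k_a),\qquad N=N_{j+1},\qquad r=r_{j+1}. \]
We obtain an $N_{j+1}^2$-sheeted map $q:\widetilde L\to L$ and a map $G:\widetilde L\to(\RR^9)^{I_{j+2}}$. By (4), for each $\xi\in\widetilde L$ there is $a\in V_{j+1}$ such that
\begin{equation}
q(\xi)\in L_a,\qquad|G(\xi)-p_{j+2}(k_a)|<\gamma_{j+1}.
\end{equation}
In particular $G$ takes values in $O^{I_{j+2}}$, and $(\mu q,G)$ is a $(j+1)$-pair on $\widetilde L$.

(3) Let $\xi$ and $a$ be as in (6). The point $F(q(\xi))$ lies in the open $2\gamma$-ball about $p_{j+1}(k_a)$, by the definition of $L_a$. The point $\bar f_{j+1}(G(\xi))$ lies in the same ball, by the choice of $\gamma_{j+1}$. This ball is convex and is contained in $O^{I_{j+1}}$. So the maps $Fq$ and $\bar f_{j+1}G$ are linearly homotopic in $O^{I_{j+1}}$. The induction hypothesis for $(\mu q,G)$ now gives
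\[ \ord q^*F_{v'}^*\tau=\ord\,(\bar f_{j+1}G)_{v'}^*\,\tau\geq2^s\qquad(v'\in I_{j+1}). \]

(4) By formula (2) of Section 4.2, the class $(\bar f_jF)_v^*\tau$ is the product of the $n_j=2N_{j+1}^2$ classes $F_{v'}^*\tau$, where $v'$ runs over the children of $v$. Divide them into two groups of $N_{j+1}^2$ classes. By Proposition 3.1 the product of each group has order at least $2^s$ on $L$. By Lemma 3.1 (i) the whole product has order at least $2^{s+1}$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition 2.1]
We take the objects constructed in Sections 4.2 and 5.1, and $\eta=\gamma_0/2$. Every class in $H_m(Z_J;\QQ)$ comes from a compact polyhedron mapped into $Z_J$. Such a polyhedron is a retract of an open subset of a Euclidean space. So it suffices to prove that for every map $(\theta,\mu):L\to Z_J$ on a manifold, the map $\theta:L\to\Theta_J$ induces zero on $H_m(\ \cdot\ ;\QQ)$.

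Put $F=g_J\theta$. Given $z\in L$, take $k\in K$ as in the definition of $Z_J$. By Lemma 5.2 (i) there is $a\in A_0(\mu(z))$ with $k\in K_a$. Then
\[ |F(z)-p_1(k_a)|<\gamma_0/2+r_0<\gamma_0 . \]
Thus $(\mu,F)$ is a $0$-pair, and $\theta^*(f_0g_J)^*\tau$ is trivial by Proposition 5.1.

We may replace $\theta$ by a homotopic smooth map. By Lemma 4.2 the trivial class above is represented by $(0,\theta^*\omega)$, so $\theta^*\omega$ is exact. Since $[\omega]$ spans $H^m(\Theta_J;\RR)$, the map $\theta$ induces zero on $H_m(\ \cdot\ ;\QQ)$.
\end{proof}

\section{Some problems}

By Theorem 1.2, a positive answer to the following question has to use more about manifolds than the local contractibility of their homeomorphism groups.

\begin{problem}
For which compact manifolds $M$ is ${\mathcal H}(M)$ an algebraic ANR over $\QQ$? What happens for the subgroup of Lipschitz homeomorphisms of a compact PL manifold?
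\end{problem}

The convex set in Theorem 1.1 is $\sigma$-compact. Our construction does not give a compact one.

\begin{problem}
Is every compact convex subset of a metric linear space an algebraic ANR over $\QQ$?
\end{problem}

The fixed point theorems of \cite{Ca3} are proved for algebraic ANR's, so they do not apply to the space $E$.

\begin{problem}
Does every map $E\to E$ with relatively compact image have a fixed point?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AS} M.~Atiyah and G.~Segal, Twisted $K$-theory and cohomology, in: Inspired by S.~S.~Chern, World Scientific, 2006, 5--43.

\bibitem{CC} J.~H.~Case and R.~E.~Chamberlin, Characterizations of tree-like continua, Pacific J. Math. 10 (1960), 73--84.

\bibitem{Ca1} R.~Cauty, Un espace m\'etrique lin\'eaire qui n'est pas un r\'etracte absolu, Fund. Math. 146 (1994), 85--99.

\bibitem{Ca2} R.~Cauty, Solution du probl\`eme de point fixe de Schauder, Fund. Math. 170 (2001), 231--246.

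\bibitem{Ca3} R.~Cauty, R\'etractes absolus de voisinage alg\'ebriques, 2005.

\bibitem{Ce} A.~V.~\v Cernavski\u\i, Local contractibility of the group of homeomorphisms of a manifold, Mat. Sb. 79 (1969), 307--356.

\bibitem{DT} T.~Dobrowolski and H.~Toru\'nczyk, Separable complete ANR's admitting a group structure are Hilbert manifolds, Topology Appl. 12 (1981), 229--235.

\bibitem{Dr} A.~N.~Dranishnikov, On a problem of P.~S.~Aleksandrov, Mat. Sb. 135 (1988), 551--557.

\bibitem{EK} R.~D.~Edwards and R.~C.~Kirby, Deformations of spaces of imbeddings, Ann. of Math. 93 (1971), 63--88.

\bibitem{Fe} S.~Ferry, The homeomorphism group of a compact Hilbert cube manifold is an ANR, Ann. of Math. 106 (1977), 101--119.

\bibitem{HC} W.~Herer and J.~P.~R.~Christensen, On the existence of pathological submeasures and the construction of exotic topological groups, Math. Ann. 213 (1975), 203--210.

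\bibitem{Hu} S.-T.~Hu, Theory of Retracts, Wayne State Univ. Press, 1965.

\bibitem{Ka} D.~S.~Kahn, An example in \v Cech cohomology, Proc. Amer. Math. Soc. 16 (1965), 584.

\bibitem{LM} R.~Luke and W.~K.~Mason, The space of homeomorphisms on a compact two-manifold is an absolute neighborhood retract, Trans. Amer. Math. Soc. 164 (1972), 275--285.

\bibitem{Sc} A.~S.~Schwarz, The genus of a fiber space, Amer. Math. Soc. Transl. (2) 55 (1966), 49--140.

\bibitem{Us} V.~V.~Uspenski\u\i, A universal topological group with a countable base, Funct. Anal. Appl. 20 (1986), 160--161.

\bibitem{We} J.~E.~West, Open problems in infinite-dimensional topology, in: Open Problems in Topology (J.~van Mill and G.~M.~Reed, eds.), North-Holland, 1990, 523--597.

\bibitem{Wh} J.~H.~C.~Whitehead, An expression of Hopf's invariant as an integral, Proc. Nat. Acad. Sci. U.S.A. 33 (1947), 117--123.

\bibitem{Ya} T.~Yagasaki, The groups of PL and Lipschitz homeomorphisms of noncompact 2-manifolds, arXiv:math/0010224.

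\end{thebibliography}

\end{document}
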